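\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\br}[2]{\left\langle #1\right\rangle_{#2}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\CLS}{C_{\mathrm{LS}}}

\begin{document}

\title[Logarithmic Sobolev inequality up to the critical attraction]
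{Uniform many-particle logarithmic Sobolev inequality and heat kernel bounds up to the critical strength of attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a logarithmic Sobolev inequality for the attractive logarithmic gas in $\R^d$, $d\ge2$, confined by a harmonic or a more general radial potential. The constant depends neither on the number $N$ of particles nor on the regularization, and the strength of attraction can be any number below the collapse threshold $2d$. For $d=2$ this is the whole subcritical range of the Keller--Segel particle system. In the same range we prove two-sided heat kernel bounds with Gaussian exponents independent of $N$ and with prefactors $C^{\pm N}$. We also show that the confined system mixes in time $O(\log N)$, even from a total collision, and obtain an entropy--entropy production inequality for the Keller--Segel equation at every subcritical mass.
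\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\textbf{1.}~Consider $N\ge2$ Brownian particles in $\R^d$, $d\ge2$, that move in a potential $V$ and attract each other with strength $\nu>0$:
\begin{equation}\label{sde}
 dX_t^i=-\nabla V(X^i_t)\,dt-\frac{\nu}{N}\sum_{j\ne i}
 \frac{X_t^i-X_t^j}{|X_t^i-X_t^j|_\eps^2}\,dt+\sqrt2\,dB_t^i,
 \qquad |z|_\eps:=(|z|^2+\eps)^{1/2}.
\end{equation}
For $d=2$ and $\eps=0$ this is the Keller--Segel particle system of mass $2\pi\nu$. If $V$ is confining, the equilibrium is
\begin{equation}\label{gibbs}
 \mu(x)=\mu_{N,\eps}(x):=\frac1{Z_{N,\eps}}e^{-\sum_iV(x^i)}\psi_\eps(x),
 \qquad \psi_\eps(x):=\prod_{i<j}|x^i-x^j|_\eps^{-\nu/N}.
\end{equation}
The weight $\psi_0$ is homogeneous of degree $-\nu(N-1)/2$ in the $d(N-1)$ relative coordinates. For $\nu\ge2d$ it is therefore not locally integrable, and there is no equilibrium. So the largest range that one can hope for is
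\begin{equation}\label{range}
 0<\nu<2d.
\end{equation}

For a harmonic $V$, Boutiah, Kinzebulatov and Madou \cite{BKM} proved a spectral gap inequality, uniform in $N$ and $\eps$, when $d\ge3$ and $\nu<(d-2)^2/(3d)$, and when $d=2$ and $\nu<4$. In dimension three their condition reads $\nu<1/9$, whereas collapse occurs at $\nu=6$. They used this inequality to prove two-sided heat kernel bounds whose constants depend on $N$ in an unspecified way.

We treat the whole range \eqref{range} in every dimension. We replace the spectral gap by the logarithmic Sobolev inequality, and we control the dependence of the heat kernel bounds on $N$. Both points matter for large $N$. A typical initial law is at $L^2$ distance $e^{cN}$ or more from equilibrium, so a uniform spectral gap by itself gives a relaxation time of order $N$. The relative entropy is only of order $N$, and its decay gives a time of order $\log N$.

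\medskip

\textbf{2.}~Whenever a confinement is present, we assume that for some $c,C>0$
\begin{equation}\label{V}
 V\in C^2(\R^d),\qquad \|\nabla^2V\|_\infty<\infty,\qquad y\cdot\nabla V(y)\ge c|y|^2-C .
\end{equation}
We write $\br f\mu:=\int f\,d\mu$ and $\Ent_\mu(f):=\br{f\log f}\mu-\br f\mu\log\br f\mu$.

\begin{theorem}[Uniform many-particle logarithmic Sobolev inequality]\label{thm-lsi}
Let $d\ge2$ and $0<\nu<2d$. Let $V\in C^2$ be radial and uniformly convex, with bounded Hessian. There is $\CLS=\CLS(d,\nu,V)<\infty$ such that
\begin{equation}\label{lsi}
 \Ent_{\mu_{N,\eps}}(f^2)\le \CLS\br{|\nabla f|^2}{\mu_{N,\eps}}
\end{equation}
for all $N\ge2$, all $\eps\ge0$ and all real $f\in L^2(\mu_{N,\eps})\cap W^{1,2}_{\rm loc}(\R^{dN})$.
\end{theorem}

No symmetry is required of $f$. For $V(y)=|y|^2/(4s)$, which is the setting of \cite{BKM}, scaling gives $\CLS=C(d,\nu)s$. Potentials that are not radial or not convex are treated in Theorem~\ref{thm-general}, under a hypothesis on the mean-field equation.

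\begin{remark}
For $d=2$ the spectral gap equals the Gaussian one for all $\nu<4$ \cite[Theorem~3]{BKM}. The analogous statement for \eqref{lsi} is false: necessarily $\CLS\to\infty$ as $\nu\uparrow2d$. Indeed, let $N=2$, $\eps=0$, and fix $0\ne f\in C_c^\infty$ supported away from the collisions. As $\nu\uparrow 2d$, the ratio $\br{|\nabla f|^2}\mu/\br{f^2}\mu$ stays bounded, while $\Ent_\mu(f^2)/\br{f^2}\mu\ge-\log\mu(\operatorname{supp}f)\to\infty$.
\end{remark}

\begin{remark}
In its smaller range of $\nu$, \cite[Theorem~1]{BKM} has two features that Theorem~\ref{thm-lsi} lacks. Its constant is explicit, whereas ours comes from a compactness argument. It also allows each particle to have its own centre of confinement.
\end{remark}

\textbf{3.}~For regular interactions, uniform logarithmic Sobolev inequalities are known under weak dependence \cite{GLWZ}, for flat-convex energies \cite{W}, and under conditions on the free energy \cite{BBD,Mo}. Their connection with phase transitions was put forward in \cite{DGPS}. For \emph{repulsive} Coulomb interactions they were proved by Rosenzweig \cite{R} in the plane at all temperatures, and by Guillin, Liu, Nectoux and Wu \cite{GLNW} on the torus at weak coupling. For the attractive gas on the torus, see \cite{CRS} for the mean-field dynamics and Delgadino, Gvalani and Rosenzweig \cite{DGR} for a uniform bound on the partition function. We know of no earlier $N$-uniform logarithmic Sobolev inequality for the attractive gas, for any $\nu>0$.

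We take the following scheme from \cite{W,R,GLNW}: prove an inequality for one particle with the others frozen, sum it using Han's inequality, and remove the resulting defect by Rothaus' lemma. Attraction creates two obstacles. First, the one-particle inequality is not uniform for $\nu>d$, because a cluster of frozen particles can produce a non-integrable well. Second, the interaction energy is concave, so it has the wrong sign in the summation.

We therefore localize in the empirical measure. A virial estimate shows that large clusters cost Dirichlet energy of order $N$. It rests on a three-point inequality of Fournier and Tardy \cite{FT}, see also \cite{T}. We deduce that staying away from the mean-field steady states also costs energy of order $N$ (Proposition~\ref{far}). Near a stable steady state the summation can be carried out, because the conditional partition functions compensate for the sign (Proposition~\ref{near}). Finally, we show that in the range \eqref{range} the steady state is unique and stable in every dimension (Proposition~\ref{steady}). For $d=2$, $\eps=0$ and harmonic $V$ this last fact is known, see \cite{BKLN,CD}.

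\medskip

\textbf{4.}~We give two consequences. Relative entropy is denoted by $H(\cdot|\cdot)$.

\begin{corollary}\label{cor-mix}
Under the hypotheses of Theorem~\ref{thm-lsi}, let $P_t$ be the law of the solution of \eqref{sde} with $\eps>0$ and $X_0=x\in\R^{dN}$. Then, with $C=C(d,\nu,V)$,
\[
 H(P_t|\mu_{N,\eps})\le Ce^{-4t/\CLS}(N+|x|^2),\qquad t\ge1 .
\]
In particular, the total variation mixing time from $x$ is $O(\log(N+|x|^2))$.
\end{corollary}

By lower semicontinuity, the estimate passes to every weak limit point of $P_t$ as $\eps\downarrow0$. Next, define the free energy and its dissipation by
\begin{align*}
 \cF_\eps(m)&:=\int m(\log m+V)+\frac\nu2\iint\log|y-z|_\eps\,m(y)m(z)\,dy\,dz,\\
 \cI_\eps(m)&:=\int\bigl|\nabla(\log m+V+\nu\log|\cdot|_\eps*m)\bigr|^2m .
\end{align*}

\begin{corollary}\label{cor-ks}
Under the hypotheses of Theorem~\ref{thm-lsi}, let $\rho$ be the steady state for $\eps=0$ given by Proposition~\ref{steady}. Every bounded probability density $m$ with finite second moment and with $\sqrt m\in W^{1,2}(\R^d)$ satisfies
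\[
 0\le\cF_0(m)-\cF_0(\rho)\le\tfrac14\CLS\,\cI_0(m).
\]
\end{corollary}

For $d=2$ and $V=|y|^2/2$ this is an entropy--entropy production inequality for the Keller--Segel equation in self-similar variables. It holds for every mass below $8\pi$, without radial symmetry. Exponential convergence for this equation was obtained earlier by linearization \cite{CD,EM} and, for radial data, by optimal transport \cite{CC}.

\medskip

\textbf{5.}~Now let $V=0$, and let $p_\eps(t,x,y)$ be the transition density of \eqref{sde}. Define the collision weight at scale $\sqrt t$ by
\[
 \varphi_{t,\eps}(x):=\prod_{i<j}\Bigl(1\vee\frac{\sqrt t}{|x^i-x^j|_\eps}\Bigr)^{\nu/N}.
\]
It agrees with the weight of \cite{BKM} up to a factor $C^{\pm N}$.

\begin{theorem}[Heat kernel bounds]\label{thm-heat}
Let $d\ge2$ and $0<\nu<2d$. There is $C=C(d,\nu)$ such that, for all $N\ge2$, $\eps>0$, $t>0$ and $x,y\in\R^{dN}$,
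\begin{equation}\label{heat}
 C^{-N}e^{-C|x-y|^2/t}\ \le\ \frac{t^{dN/2}\,p_\eps(t,x,y)}{\varphi_{t,\eps}(y)}\ \le\ C^{N}e^{-|x-y|^2/(Ct)} .
\end{equation}
\end{theorem}

Thus $N^{-1}\log p_\eps$ is estimated from both sides with constants independent of $N$. As $\eps\downarrow0$, the weight $\varphi_{t,\eps}$ increases to $\varphi_{t,0}$, which is integrable against Gaussians by \eqref{mass} below. Hence every weak limit point of $p_\eps(t,x,y)\,dy$ has a density that satisfies \eqref{heat} with $\eps=0$ almost everywhere. For $\nu\ge2d$ the lower bound cannot hold uniformly in $\eps$, since $\varphi_{t,0}$ is then not locally integrable.

\medskip

\textbf{6.}~With $N$-dependent constants and for $d\ge3$, the upper bound is proved in \cite{BK,BKM} for $\nu<2(d-2)$, and the lower bound in \cite{BKM} for $\nu<(d-2)^2/(5d)$. It is noted in \cite{BKM} that for fixed $N$ the theory of Muckenhoupt weights \cite{FKS} reaches $\nu<2d$. The new content of Theorem~\ref{thm-heat} is therefore the dependence on $N$. Our upper bound uses Davies' method \cite{D} with a weight frozen in time, as in \cite{MS,BKM}. Our lower bound uses no spectral gap. The virial estimate disperses the initial clusters, and dispersed configurations are joined by Brownian bridges that are kept apart by the Lov\'asz local lemma.

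\section{Notation}

\begin{itemize}[leftmargin=1.5em]
\item We always assume \eqref{range}. Positive constants $c,C$ may depend on $d,\nu,V$ and on parameters shown as subscripts. They never depend on $N$ or $\eps$. Measures are identified with their densities, and balls are open.

\item In all $N$-particle arguments $0<\eps<\infty$. This is enough, since \eqref{lsi} for $\eps=0$ follows by monotone convergence. For $\eps>0$ it suffices, by cutoff and mollification, to prove \eqref{lsi} for bounded Lipschitz $f$.

\item Put $x^{ij}:=x^i-x^j$, $\psi:=\psi_\eps$, $\varphi:=\varphi_{1,\eps}\ge1$, $b:=-\nabla\log\psi$ and $\bar b:=-\nabla\log\varphi$. Only pairs with $|x^{ij}|_\eps\ge1$ contribute to $h:=b-\bar b$, so
\begin{equation}\label{h}
 h=\nabla\log(\varphi/\psi),\qquad |h|\le\nu\sqrt N .
\end{equation}
The two Dirichlet forms are $\cE(f):=\br{|\nabla f|^2}\mu$ and $\cD(g):=\br{|\nabla g|^2}\varphi$.

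\item As in \cite{K}, the inequality of arithmetic and geometric means gives $\varphi_{1,0}\le N^{-1}\sum_i\prod_{j\ne i}(1\vee|x^{ij}|^{-1})^{\nu/2}$. Integrating the $i$-th term first in the variables $x^j$, $j\neq i$, and using $\nu/2<d$, we get
\begin{equation}\label{mass}
 \int e^{-a|x-\xi|^2}\varphi_{1,0}(x)\,dx\le C_a^N\qquad(a>0,\ \xi\in\R^{dN}).
\end{equation}

\item Put $L:=N^{-1}\sum_j\delta_{x^j}$, $L^i:=N^{-1}\sum_{j\ne i}\delta_{x^j}$ and $Q_r(m):=\sup_ym(B(y,2r))$. Put
\[
 \gamma:=\tfrac12\min\{1,d-\tfrac\nu2\},\qquad \Phi(x):=N^{-2}\sum_{i\ne j}|x^{ij}|^{-\gamma}.
\]
Jensen's inequality, and counting the pairs inside a ball, give
\begin{equation}\label{Phi}
 \log\varphi\le CN\log(1+\Phi),\qquad
 \Phi\ge\tfrac12Q_r(L)^2(4r)^{-\gamma}\quad\text{if }NQ_r(L)\ge2 .
\end{equation}

\item For a probability measure $P$ on $\R^{dN}$, $P_i$ is the conditional law of $x^i$ given the other particles. We use the entropy inequality and Han's inequality,
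\begin{equation}\label{ent}
 \br FP\le H(P|Q)+\log\br{e^F}Q,\qquad
 H(P|\rho^{\otimes N})\le\sum_i\br{H(P_i|\rho)}P .
\end{equation}
For a function $F$ of independent variables we use the Efron--Stein inequality $\Var F\le\frac12\sum_i\mathbb E(F-F^{(i)})^2$, where the $i$-th variable is resampled in $F^{(i)}$. We also use McDiarmid's inequality: if $|F-F^{(i)}|\le a$ for all $i\le N$, then $\mathbb P(F\ge\mathbb EF+t)\le e^{-2t^2/(Na^2)}$. All four can be found in \cite{BLM}.
\end{itemize}

\section{Auxiliary estimates used in the proofs of Theorems \ref{thm-lsi} and \ref{thm-heat}}

\subsection{A many-particle entropy estimate}
Put $\alpha(t):=\min\{t^{-\gamma},t^{-1}\}$ and
\[
 \Psi(x):=\frac1N\sum_{i<j}\int_0^{|x^{ij}|}t\alpha(t)\,dt,\qquad Y:=\nabla\Psi,\qquad
 Y^i=\frac1N\sum_{j\ne i}\alpha(|x^{ij}|)x^{ij}.
\]
Then $Y\in W^{1,1}_{\rm loc}$ and $|Y|\le\sqrt N$.

\begin{lemma}[Virial estimate]\label{virial}
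For $B=b$ and for $B=\bar b$ we have, almost everywhere,
\[
 \Div Y-B\cdot Y\ge\gamma N\Phi-CN .
\]
\end{lemma}

\begin{proof}
In both cases $B^i=\frac\nu N\sum_j\beta(|x^{ij}|)x^{ij}$, where $\beta$ is non-increasing and $0\le\beta(t)\le t^{-2}$. We first recall the inequality of \cite{FT}: if $z_1+z_2+z_3=0$, then
\begin{equation}\label{three}
 \Bigl(\sum_l\alpha(|z_l|)z_l\Bigr)\cdot\Bigl(\sum_l\beta(|z_l|)z_l\Bigr)\ge0 .
\end{equation}
If some $z_l=0$, both sums vanish. Otherwise let $0<|z_1|\le|z_2|\le|z_3|$, and subtract $\alpha(|z_2|)\sum z_l=0$ from the first sum and $\beta(|z_2|)\sum z_l=0$ from the second. Each sum becomes a non-negative combination of $z_1$ and $-z_3$. Since $-2z_1\cdot z_3=|z_1|^2+|z_3|^2-|z_2|^2\ge0$, \eqref{three} follows.

Put $a_{ij}:=\alpha(|x^{ij}|)x^{ij}$, $b_{ij}:=\beta(|x^{ij}|)x^{ij}$ and $a_{ii}=b_{ii}:=0$. Sum \eqref{three} for $(x^{ij},x^{jk},x^{ki})$ over all $i,j,k$. By antisymmetry the result is
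$3N\sum_{i,j}a_{ij}\cdot b_{ij}-6\sum_{i,j,k}a_{ij}\cdot b_{ik}\ge0$. Hence
\[
 B\cdot Y=\frac\nu{N^2}\sum_{i,j,k}a_{ij}\cdot b_{ik}\le\frac\nu{2N}\sum_{i\ne j}\alpha(|x^{ij}|).
\]
The divergence of $\alpha(|z|)z$ is $(d-\gamma)|z|^{-\gamma}$ for $|z|<1$ and is positive for $|z|>1$. It remains to note that $d-\gamma-\nu/2\ge\gamma$.
\end{proof}

For a finite measure $m$ on $\R^d$, $0<r\le1$ and $\eps\in[0,\infty]$, define
\[
 w_{m,r}(y):=\exp\Bigl(\nu\int\log_+\frac r{|y-z|_\eps}\,m(dz)\Bigr)\ge1 .
\]
Part (i) of the next lemma says that this is an $A_1$ weight. Parts (ii) and (iii) are then in the spirit of \cite{FKS}.

\begin{lemma}\label{weight}
Let $w=w_{m,r}$, where $\nu Q_r(m)\le a<d$. With $C=C(d,a)$, the following hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item The average of $w$ over $B(y,t)$ is at most $Cw(y)$ for all $t>0$, and at most $C$ for $t\ge r$. Consequently $\kappa*w\le C\|\kappa\|_{L^1}w$ for every radial non-increasing $\kappa\ge0$.
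\item If $g\in W^{1,2}_{\rm loc}$ and $\br{g^2}w=1$, then $\br{g^2\log g^2}w\le C\log(2+\br{|\nabla g|^2}w)$.
\item If $\theta\in\R^d$ and $g$ is Lipschitz with compact support, then
\[
 |\theta|^2\br{g^2e^{-\theta\cdot y}}w\le C\br{|\nabla g|^2e^{-\theta\cdot y}}w .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $t\le r$ and $y'\in B(y,t)$. Only points $z\in B(y,2r)$ contribute to $w(y')$, and
\[
 \log_+\frac r{|y'-z|_\eps}\le\log_+\frac r{|y-z|_\eps}+\log\Bigl(1+\frac t{|y'-z|}\Bigr).
\]
Let $\tilde m$ be the normalized restriction of $m$ to $B(y,2r)$; if the restriction vanishes, there is nothing to prove. By Jensen's inequality,
\[
 w(y')\le w(y)\int(1+t/|y'-z|)^a\,\tilde m(dz).
\]
For $t=r$ the factor $w(y)$ can be omitted. Now average over $y'$, using $a<d$. For $t>r$, cover $B(y,t)$ by $C(t/r)^d$ balls of radius $r$ and use $w\ge1$. The last claim follows by writing $\kappa$ as a mixture of indicators of balls.

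(ii) For a unit vector $\omega$ we have $g(y)=\int_0^1[g+(1-t)\omega\cdot\nabla g](y-t\omega)\,dt$. Squaring and averaging over $\omega$ gives $g^2\le\kappa*(g^2+|\nabla g|^2)$ with $\kappa(z)=C|z|^{1-d}\mathbf 1_{|z|<1}$. Fix $1<q<d/(d-1)$. By Minkowski's inequality, (i) and $w\ge1$,
\[
 \|g^2\|_{L^q(w)}\le\int(g^2+|\nabla g|^2)(\kappa^q*w)^{1/q}\le C\br{g^2+|\nabla g|^2}w .
\]
By Jensen's inequality, $\br{g^2\log g^2}w\le\frac q{q-1}\log\|g^2\|_{L^q(w)}$.

(iii) Let $\theta\neq0$. Average the identity $g(y)=\int_0^\infty\omega\cdot\nabla g(y-t\omega)\,dt$ over the cap $\omega\cdot\theta\ge|\theta|/2$. This gives $|g|e^{-\theta\cdot y/2}\le\kappa*F$, where $F=|\nabla g|e^{-\theta\cdot y/2}$ and $\kappa(z)=C|z|^{1-d}e^{-|\theta||z|/4}$. Here $\|\kappa\|_{L^1}=C/|\theta|$. Now use $(\kappa*F)^2\le\|\kappa\|_{L^1}\,\kappa*F^2$ and (i).
\end{proof}

\begin{proposition}\label{euclid}
Let $g\in W^{1,2}(\R^{dN})$, and let $P=g^2\varphi$ be a probability density with finite second moment. Then
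\[
 \br\Phi P\le C\Bigl(1+\frac{\cD(g)}N\Bigr),\qquad
 \int P\log P\le CN\log\Bigl(2+\frac{\cD(g)}N\Bigr).
\]
\end{proposition}

\begin{proof}
Integration by parts gives $\br{\Div Y-\bar b\cdot Y}P=-2\br{gY\cdot\nabla g}\varphi\le2\sqrt{N\cD(g)}$. So the first estimate follows from Lemma~\ref{virial}.

Let $r_i$ be the largest $r\in\{1,\frac12,\frac14,\dots\}$ with $Q_r(L^i)\le\frac12$. It exists off the collision set because $1/N\le\frac12$, and it does not depend on $x^i$. If $r_i<1$, then $Q_{2r_i}(L)>\frac12$. Hence, by \eqref{Phi},
\[
 \log(1/r_i)\le C\log(2+\Phi).
\]
Put $w_i:=w_{L^i,r_i}$ and write $P_i=g_i^2w_i$. As a function of $x^i$, the weight $\varphi$ is a multiple of $w_{L^i,1}$, and $\log(w_{L^i,1}/w_i)$ is $(\nu/r_i)$-Lipschitz. Therefore
\[
 \br{|\nabla g_i|^2}{w_i}\le2D_i+\nu^2r_i^{-2},\qquad
 D_i:=\frac{\int|\nabla_ig|^2\varphi\,dx^i}{\int g^2\varphi\,dx^i},\qquad \sum_i\br{D_i}P\le\cD(g).
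\]
Han's inequality with a Gaussian $\rho$ gives, after the second moments cancel, $\int P\log P\le\sum_i\br{\int P_i\log P_i}P$. By Lemma~\ref{weight}(ii) with $a=\nu/2$, the right-hand side is at most
\[
 \sum_i\br{C\log(2+D_i)+C\log(1/r_i)+\log w_i(x^i)}P .
\]
Finally, $\sum_i\log w_i(x^i)\le2\log\varphi$. We conclude by \eqref{Phi}, Jensen's inequality and the first estimate.
\end{proof}

\subsection{The confined system}
In this subsection we assume only \eqref{V}. Since $|z|_\eps/\sqrt{1+\eps}$ lies between $1$ and $|z|$, a suitable constant multiple $\tilde\psi_\eps$ of $\psi_\eps$ satisfies
\begin{equation}\label{tilde}
 e^{-C(N+|x|^2)}\le\tilde\psi_\eps\le\varphi_{1,0}.
\end{equation}
Off the collision set it extends continuously to $\eps\in[0,\infty]$.

\begin{proposition}\label{crude}
Let $P=f^2\mu$ be a probability density with $\cE=\cE(f)<\infty$. Then
\begin{gather}
 \br{|x|^2+N\Phi}P\le C(N+\cE),\label{crude1}\\
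 \Ent_\mu(f^2)\le CN\log(2+\cE/N)+C\br{|x|^2}P\le C'(N+\cE).\label{crude2}
\end{gather}
\end{proposition}

\begin{proof}
By density we may take $f\in C_c^\infty$. Integrate by parts against the vector field $x$. Since $x\cdot b\ge0$,
\[
 \br{\textstyle\sum_ix^i\cdot\nabla V(x^i)}P\le dN+2\bigl(\cE\br{|x|^2}P\bigr)^{1/2}.
\]
With \eqref{V} this bounds $\br{|x|^2}P$. Now write $P=g^2\varphi$. By \eqref{h},
\[
 \cD(g)\le2\cE+C\br{N+|x|^2}P\le C'(N+\cE).
\]
By \eqref{tilde} and \eqref{mass}, $-\log\mu\le C(N+|x|^2)$. The remaining claims follow from Proposition~\ref{euclid}.
\end{proof}

The next lemma is a form of a known principle: a defective logarithmic Sobolev inequality and a weak Poincar\'e inequality imply a tight inequality, cf.\ \cite{RW}.

\begin{lemma}\label{tight}
Let probability densities $\mu_n$ on Euclidean spaces satisfy
\begin{equation}\label{defective}
 \Ent_{\mu_n}(f^2)\le C\br{|\nabla f|^2+f^2}{\mu_n}
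\end{equation}
for all bounded Lipschitz $f$. Suppose that their logarithmic Sobolev constants tend to infinity. Then there are Lipschitz functions $0\le f_n\le1$ with
\begin{equation}\label{badf}
 \br{|\nabla f_n|^2}{\mu_n}\to0,\qquad\liminf\Var_{\mu_n}f_n>0 .
\end{equation}
This is impossible if the $\mu_n$ are defined on one space, are relatively compact in $L^1$, and are locally uniformly bounded away from zero.
\end{lemma}

\begin{proof}
By Rothaus' lemma \cite[Proposition~5.1.3]{BGL}, \eqref{defective} and a Poincar\'e inequality with constant $C_P$ give a logarithmic Sobolev inequality with constant $C+(C+2)C_P$. So the Poincar\'e constants tend to infinity. Subtracting a median from a test function and taking the positive or the negative part, we find $g_n\ge0$ with
\[
 \mu_n(g_n=0)\ge\tfrac12,\qquad \br{g_n^2}{\mu_n}=1,\qquad \br{|\nabla g_n|^2}{\mu_n}\to0 .
\]
By \eqref{defective}, there is $M$ with $\br{(g_n\wedge M)^2}{\mu_n}\ge\frac12$ for all $n$. Then $\Var_{\mu_n}(g_n\wedge M)\ge\frac14$, and we take $f_n=(g_n\wedge M)/M$.

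Under the last hypotheses, along a subsequence $f_n$ converges to a constant in $L^2_{\rm loc}$ and $\mu_n$ converges in $L^1$. Then the variances tend to zero.
\end{proof}

\subsection{One particle in the field of the others}
Let $\cM$ be the compact space of measures on $\R^d$ of mass at most one, with the vague topology. Choose $1$-Lipschitz functions $e_l\in C_c^\infty$ with $|e_l|\le1$ whose span is dense in $C_0(\R^d)$. The Hilbert norm
\[
 \|m\|^2=(m,m):=\sum_{l\ge1}2^{-l}\br{e_l}m^2
\]
metrizes $\cM$. For $0<r\le1$, the set $\cM_r:=\{m\in\cM:Q_r(m)\le\frac12\}$ is closed. For $\eps\in[0,\infty]$ put
\[
 G_\eps(y,z):=-\nu\log\frac{|y-z|_\eps}{|z|_{1+\eps}},\qquad
 G_\eps m:=\int G_\eps(\cdot,z)\,m(dz),\qquad
 \cT_\eps m:=\frac{e^{-V+G_\eps m}}{\int e^{-V+G_\eps m}},
\]
with $G_\infty:=0$. The conditional laws of $\mu$ are $\mu_i=\cT_\eps L^i$.

We split the kernel as
\begin{equation}\label{split}
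 G_\eps(y,z)=\nu\log_+\frac r{|y-z|_\eps}+G_{\eps,r}(y,z),\qquad
 G_{\eps,r}(y,z):=-\nu\log\frac{|y-z|_\eps\vee r}{|z|_{1+\eps}} .
\end{equation}
The function $G_{\eps,r}$ is $(\nu/r)$-Lipschitz in $y$, and $|G_{\eps,r}(0,z)|\le\nu\log(\sqrt2/r)$. For fixed $y$ it is continuous in $(\eps,z)$, and it tends to zero as $\eps+|z|\to\infty$.

\begin{lemma}\label{one}
\begin{enumerate}[label={\rm(\roman*)}]
\item The map $(\eps,m)\mapsto G_\eps m$ is continuous from $[0,\infty]\times\cM$ to $L^1_{\rm loc}$. The map $(\eps,m)\mapsto\cT_\eps m$ is continuous from $[0,\infty]\times\cM_r$ to $L^1$.
\item If $m\in\cM_r$ and $m\le\cT_\eps m$, then $\cT_\eps m\le C_re^{-c|y|^2}$.
\item For $m\in\cM_r$ and $\eps\in[0,\infty]$, the measure $\cT_\eps m$ satisfies the logarithmic Sobolev inequality, and hence the Poincar\'e inequality, with a constant $C_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $r$, the function $G_{\eps,r}m$ depends continuously on $(\eps,m)$, locally uniformly in $y$. The rest of $G_\eps m$ has $L^1$ norm at most $Cr^d$. Letting $r\to0$ proves the first claim.

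Now let $m\in\cM_r$, $w=w_{m,r}$ and $\tau=\cT_\eps m$. Fix $q>1$ with $q\nu/2<d$. Lemma~\ref{weight}(i), applied to $w^q=w_{qm,r}$, bounds $w$ in $L^q$ of every unit ball. So the functions $e^{-V+G_\eps m}\le C_rwe^{-c|y|^2}$ are uniformly integrable and tight, and (i) follows. Also $\|\tau\|_{L^q}\le C_r$. If $m\le\tau$, then $w\le C_r$ by H\"older's inequality, which proves (ii).

For (iii), take a partition of unity $\sum_{a\in\mathbb Z^d}\chi_a^2=1$ formed by translates of a function in $C_c^\infty$. Put $\theta=\nabla V(a)$. On the support of $\chi_a$, the function $\log(\tau/w)+\theta\cdot y$ has oscillation at most $C_r$, and $|y|\le C(1+|\theta|)$. Applying Lemma~\ref{weight}(iii) to $\chi_af$ and summing over $a$, we get
\begin{equation}\label{lyap}
 \br{|y|^2f^2}\tau\le C_r\br{|\nabla f|^2+f^2}\tau .
\end{equation}
Moreover, $|\log(\tau/w)|+|\nabla\log(\tau/w)|^2\le C_r(1+|y|^2)$. So Lemma~\ref{weight}(ii) for $g=f\sqrt{\tau/w}$, together with \eqref{lyap}, gives \eqref{defective} for $\tau$ with a constant $C_r$. By (i) and Lemma~\ref{tight}, the logarithmic Sobolev constants are bounded.
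\end{proof}

\section{Uniqueness and stability of the steady state}

Let $\eps\in[0,\infty]$. A \emph{steady state} is a fixed point $\rho$ of $\cT_\eps$ that lies in some $\cM_r$. By Lemma~\ref{one}(ii), $\rho\le C_re^{-c|y|^2}$. For $\eps<\infty$ the equation reads
\[
 \log\rho=-V+\phi+{\rm const},\qquad\phi:=-\nu\log|\cdot|_\eps*\rho .
\]
For any probability density $\rho\le Ce^{-c|y|^2}$, define the \emph{centring} of $G_\eps$ by
\[
 k(y,z):=G_\eps(y,z)-\int G_\eps(y',z)\rho(dy')-\int G_\eps(y,z')\rho(dz')+\iint G_\eps\,d\rho\,d\rho .
\]
For $\eps<\infty$ it is also the centring of $-\nu\log|y-z|_\eps$, so it is symmetric. By \eqref{split},
\begin{equation}\label{k}
 |k(y,z)|\le C_r(1+|y|)+\nu\log_+\frac r{|y-z|_\eps},\qquad\sup_z\|k(\cdot,z)\|_{L^4(\rho)}\le C .
\end{equation}
Let $K$ be the Hilbert--Schmidt operator on $L^2(\rho)$ with kernel $k$, and let $\lambda_\eps(\rho)$ be the top of its spectrum. A steady state is \emph{stable} if $\lambda_\eps(\rho)<1$. This means that the second variation of $\cF_\eps$ is positive definite.

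\begin{lemma}\label{approx}
Assume \eqref{V}. For $0<\eps<\infty$ and $N\ge2$ there is a probability density $\rho=\rho_{N,\eps}$ with $\rho=\cT_\eps((1-\frac1N)\rho)$ and $\rho\le Ce^{-c|y|^2}$. If $N\to\infty$ and $\eps\to\eps_*\in[0,\infty]$, then a subsequence converges in $L^1$ to a steady state for $\eps_*$.
\end{lemma}

\begin{proof}
For $r^2\le\eps$ the first term in \eqref{split} vanishes. So $\cT_\eps$ is continuous on all of $\cM$, and Schauder's theorem gives $\rho$. It satisfies $\nabla\rho=-(\nabla V+B)\rho$, where $B(y)=\nu'\int(y-z)|y-z|_\eps^{-2}\rho(dz)$ and $\nu'=\nu(1-\frac1N)$.

Testing this equation with $y$ gives $\br{y\cdot\nabla V}\rho\le d$, so $\br{|y|^2}\rho\le C$. Next test it with $Y(y)=\int\alpha(|y-z|)(y-z)\rho(dz)$. The proof of Lemma~\ref{virial}, with \eqref{three} integrated against $\rho^{\otimes3}$, gives
\[
 \gamma\iint|y-z|^{-\gamma}\,d\rho\,d\rho-C\le\br{\Div Y-B\cdot Y}\rho=\br{Y\cdot\nabla V}\rho\le C .
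\]
Hence $\rho\in\cM_{r_0}$ for some $r_0$ independent of $N$ and $\eps$. Now apply Lemma~\ref{one}(i),(ii).
\end{proof}

\begin{proposition}\label{steady}
Let $V$ be as in Theorem~\ref{thm-lsi}. For every $\eps\in[0,\infty]$ there is exactly one steady state, and it is stable.
\end{proposition}

\begin{proof}
Existence follows from Lemma~\ref{approx}. The case $\eps=\infty$ is trivial, so let $\eps<\infty$. Write $V(y)=v(|y|)$, where $v''\ge c_V>0$ and $v'(t)\ge c_Vt$. Let $\rho$ be a steady state.

\smallskip\noindent\emph{Step 1} (Radial symmetry).
We use moving planes in integral form, cf.\ \cite{CLO}. Since $\rho\in L^1\cap L^\infty$, the gradient $\nabla\phi$ is bounded and uniformly continuous. Let $y^a$ be the reflection of $y$ in the plane $\{y_1=a\}$. The function
\[
 \omega(a):=\inf_{y_1>a}\frac{\phi(y^a)-\phi(y)}{y_1-a}
 =\inf_{t>0,\ y'\in\R^{d-1}}\Bigl(-\frac1t\int_{-t}^t\partial_1\phi(a+s,y')\,ds\Bigr)
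\]
is then bounded and continuous. For $y_1>a\ge0$ we have $V(y)-V(y^a)\ge2c_Va(y_1-a)$ and
\[
 \phi(y^a)-\phi(y)=\int_{z_1>a}J_a(y,z)\bigl(\rho(z^a)-\rho(z)\bigr)dz,\qquad
 J_a(y,z):=\nu\log\frac{|y^a-z|_\eps}{|y-z|_\eps}>0 .
\]
If $\omega(a)>-2c_Va$, then $\rho(y^a)\ge\rho(y)$ for $y_1>a$, and hence $\omega(a)\ge0$. So the set
\[
 \{a>0:\omega(a)\ge0\}=\{a>0:\omega(a)>-2c_Va\}
\]
is open and closed in $(0,\infty)$, and it contains all large $a$. Thus $\omega\ge0$ on $[0,\infty)$. The same holds in every direction, so $\phi$ is radial and non-increasing.

\smallskip\noindent\emph{Step 2} (Convexity in the variable $s=\log|y|$).
Fix a unit vector $e$. Let $\mathcal W(s,s')$ be the average of $\log|e^s\theta-e^{s'}e|_\eps$ over $\theta\in S^{d-1}$. We claim that $\mathcal W$ is convex on $\R^2$. Define $u=u(s,s')\ge0$ by $2\cosh u=2\cosh(s-s')+\eps e^{-s-s'}$. Then
\[
 |e^s\theta-e^{s'}e|_\eps^2=e^{s+s'}(2\cosh u-2\theta\cdot e)=e^{s+s'-u}|e^u\theta-e|^2 .
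\]
Hence $\mathcal W=\frac12(s+s')+A(u)$, where $A(u)$ is the average of $\log|e^u\theta-e|-u/2$. The function $A$ is even.

The restriction of $\log|\cdot-e|$ to a two-dimensional subspace is subharmonic, so its circular means are convex in the logarithm of the radius. The uniform measure on $S^{d-1}$ is a mixture of uniform measures on great circles. Thus $A$ is convex, and so it is non-decreasing on $[0,\infty)$.

It remains to check that $u$ is convex. For $\eps=0$ we have $u=|s-s'|$. For $\eps>0$ the epigraph of $u$ is
\[
 \Bigl\{(s,s',t):\ t>|s-s'|,\quad 4e^{s+s'}\sinh\tfrac{t+s-s'}2\,\sinh\tfrac{t-s+s'}2\ge\eps\Bigr\},
\]
which is convex because $\log\sinh$ is concave. This proves the claim. Being convex and of linear growth, $\mathcal W$ is also Lipschitz.

\smallskip\noindent\emph{Step 3} (Uniqueness).
Let $m\le Ce^{-c|y|^2}$ be a positive continuous radial probability density, and let $q$ be the density of $s=\log|y|$ under $m$. Put $\mathcal V(s):=v(e^s)-d\cdot s$, so that $\mathcal V''>0$. Then
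\[
 \cF_\eps(m)=\int q(\log q+\mathcal V)+\frac\nu2\iint\mathcal W\,q\otimes q+{\rm const}.
\]
This functional is displacement convex in the sense of McCann \cite{Mc}. The density $q_0$ that corresponds to $\rho$ satisfies
\[
 q_0'/q_0=-\mathcal V'-\nu\int\partial_1\mathcal W(\cdot,s')q_0(s')\,ds' .
\]
Let $\tau$ be the increasing map that sends $q_0$ to $q$. Then
\[
 \int q\log q-\int q_0\log q_0=-\int q_0\log\tau'\ge-\int q_0(\tau'-1)=\int(\tau-s)q_0' .
\]
The integration by parts is valid because $\tau-s$ and $q_0'/q_0$ belong to $L^2(q_0)$. Bound $\mathcal W(\tau(s),\tau(s'))$ from below by the tangent plane at $(s,s')$ and use the equation for $q_0$. We obtain
\begin{equation}\label{tangent}
 \cF_\eps(m)-\cF_\eps(\rho)\ge\int\bigl[\mathcal V(\tau)-\mathcal V(s)-\mathcal V'(s)(\tau-s)\bigr]q_0(s)\,ds .
\end{equation}
The right-hand side is positive unless $m=\rho$. Two different steady states would thus each have smaller free energy than the other. So the steady state is unique.

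\smallskip\noindent\emph{Step 4} (Stability).
Let $Kf=\lambda f$ with $\lambda>0$ and $f\ne0$. Then $f$ is continuous, has mean zero, and is bounded by \eqref{k}.

Suppose that $f$ is radial. Take $m=(1+tf)\rho$ in \eqref{tangent}. The left-hand side is $\frac{t^2}2(1-\lambda)\br{f^2}\rho+o(t^2)$. Pointwise, $\tau(s)=s+t\zeta(s)+o(t)$, where $\zeta q_0=-\int_{-\infty}^sfq_0\not\equiv0$. Fatou's lemma gives $(1-\lambda)\br{f^2}\rho\ge\int\mathcal V''\zeta^2q_0>0$.

Suppose that $f$ is not radial. Its odd part with respect to some reflection is a non-zero eigenfunction, so we may assume that $f$ is odd in $y_1$. On such functions $K$ acts, in the half-space $\{y_1>0\}$, through the positive symmetric kernel $J_0$. By Step~1, the odd function $g:=-\partial_1\log\rho=\partial_1V-\partial_1\phi$ is positive in this half-space. Moreover, $Kg=-\partial_1\phi=g-\partial_1V<g$ there. Integrating over the half-space, we get
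\[
 \lambda\int|f|g\rho\le\int|f|(Kg)\rho<\int|f|g\rho .
\]
In both cases $\lambda<1$.
\end{proof}

\section{Proof of Theorem \ref{thm-lsi}}

By Proposition~\ref{steady} and the compactness of $[0,\infty]$, Theorem~\ref{thm-lsi} is a consequence of the following result.

\begin{theorem}\label{thm-general}
Assume \eqref{range} and \eqref{V}. Suppose that for some $\eps_*\in[0,\infty]$ there is only one steady state $\rho_*$, and that it is stable. Then \eqref{lsi} holds with one constant for all $N\ge2$ and all finite $\eps$ in a neighbourhood of $\eps_*$ in $[0,\infty]$.
\end{theorem}

Suppose that this is false. Then the logarithmic Sobolev constants tend to infinity along a sequence of pairs $(N,\eps)$ with $0<\eps<\infty$ and $\eps\to\eps_*$. For fixed $N$ this is excluded by \eqref{crude2}, \eqref{tilde} and Lemma~\ref{tight}. So $N\to\infty$. We fix this sequence and omit its index. The word \emph{eventually} means ``for all but finitely many terms''. Constants may now depend on the sequence, but not on the term.

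\subsection{The reference product measure}
Let $\rho=\rho_{N,\eps}$ be as in Lemma~\ref{approx}. Then $\rho\to\rho_*$ in $L^1$. Let $k$ be the corresponding centred kernel, and write $\|\cdot\|_q$ for the norm of $L^q(\rho)$. By \eqref{k} and dominated convergence, $\sqrt{\rho(y)}\,k(y,z)\sqrt{\rho(z)}$ converges in $L^2(dy\,dz)$. Hence $\lambda_\eps(\rho)\to\lambda_{\eps_*}(\rho_*)<1$. Fix $\lambda\in[\frac12,1)$ and $\kappa>0$ such that eventually
\begin{equation}\label{lambda}
 (1+\kappa)\lambda_\eps(\rho)\le\lambda .
\end{equation}
Put
\[
 \Pi:=\rho^{\otimes N},\qquad U:=\frac1N\sum_{i<j}k(x^i,x^j),\qquad
 u_i:=\int k(\cdot,z)L^i(dz),\qquad \Xi(u):=\log\br{e^u}\rho .
\]
The factor $1-\frac1N$ in the equation for $\rho$ makes the following identities exact:
\begin{equation}\label{exact}
 \mu=\mathcal Z^{-1}e^U\Pi,\qquad\mathcal Z:=\br{e^U}\Pi,\qquad
 \mu_i=e^{u_i-\Xi(u_i)}\rho,\qquad \sum_iu_i(x^i)=2U .
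\end{equation}

Since $\rho_*$ is a bounded density of full mass, there are $r_1,\delta_1>0$ such that
\begin{equation}\label{r1}
 m\in\cM,\quad\|m-\rho_*\|\le\delta_1\quad\Longrightarrow\quad Q_{r_1}(m)\le\tfrac1{16}.
\end{equation}
Indeed, choose $r_1$ with $Q_{2r_1}(\rho_*)<\frac1{16}$. If $m_n\to\rho_*$ and $m_n(B(y_n,2r_1))>\frac1{16}$, then $y_n$ can neither have a limit point nor tend to infinity.

\begin{lemma}\label{sub}
Let $\int F(\cdot,z)\rho(dz)=0$ and $\sup_z\|F(\cdot,z)\|_4\le\sigma$. For every probability measure $P$ on $\R^{dN}$,
\[
 \sum_i\br{\Bigl\|\int F(\cdot,z)L^i(dz)\Bigr\|_4^2}P\le C\sigma^2\bigl(H(P|\Pi)+1\bigr).
\]
\end{lemma}

\begin{proof}
Put $R:=\|\sum_{j\ne i}F(\cdot,x^j)\|_4$. Expanding the fourth power gives $\br{R^4}\Pi\le3N^2\sigma^4$. Changing one particle changes $R$ by at most $2\sigma$. So McDiarmid's inequality gives $\br{\exp(R^2/(C\sigma^2N))}\Pi\le e$. By the entropy inequality, $\br{R^2}P\le C\sigma^2N(H(P|\Pi)+1)$.
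\end{proof}

\subsection{Away from the steady state}

\begin{proposition}\label{far}
For every $\delta>0$ there is $c_\delta>0$ such that, eventually,
\[
 \cE(f)\ge c_\delta N\br{f^2}\mu
\]
for all bounded Lipschitz $f$ that vanish where $\|L-\rho_*\|<\delta$.
\end{proposition}

\begin{proof}
Let $P=f^2\mu$ be a probability measure. We may assume that $\cE(f)\le N$. Then $\br\Phi P\le C$ by \eqref{crude1}. By \eqref{Phi}, there is a fixed $r>0$ such that $P(Q_r(L)\le\frac18)\ge\frac12$ for $N\ge16$.

The compact set $\{m\in\cM_r:\|m-\rho_*\|\ge\delta\}$ contains no fixed point of $\cT_{\eps_*}$. By Lemma~\ref{one}(i), there is $c_0>0$ such that eventually $\|m-\cT_\eps m\|^2\ge c_0$ on this set. Put
\[
 \chi(m):=(2-8Q_r(m))_+\wedge1,\qquad
 \xi_i:=\chi(L^i)\bigl(L^i-\cT_\eps L^i,\ \delta_{x^i}-\cT_\eps L^i\bigr).
\]
Then $|\xi_i|\le4$ and $\br{\xi_i}{\mu_i}=0$, and $\xi_i=0$ unless $L^i\in\cM_r$. Let $\bar f_i:=\br f{\mu_i}$. By the Poincar\'e inequality of Lemma~\ref{one}(iii),
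\[
 \br{\xi_i}P=\br{(f-\bar f_i)(f+\bar f_i)\xi_i}\mu
 \le8\br{(f-\bar f_i)^2\mathbf 1_{L^i\in\cM_r}}\mu^{1/2}\le C\br{|\nabla_if|^2}\mu^{1/2}.
\]
Hence $\br{N^{-1}\sum_i\xi_i}P\le C\sqrt{\cE(f)/N}$.

On the other hand, $\|L-L^i\|\le1/N$ and $|\chi(L)-\chi(L^i)|\le8/N$. If one of these cutoffs is non-zero, then $L$ and all $L^i$ lie in $\cM_r$. Since $\cT$ is uniformly continuous on $[0,\infty]\times\cM_r$,
\[
 \frac1N\sum_i\xi_i=\chi(L)\|L-\cT_\eps L\|^2+o(1)
\]
uniformly in $x$. Therefore $c_0/2-o(1)\le C\sqrt{\cE(f)/N}$.
\end{proof}

\subsection{Near the steady state}

\begin{proposition}\label{near}
There is $\delta\in(0,\delta_1]$ such that, eventually,
\[
 H(P|\Pi)+|\br UP|\le C(\cE(f)+1)
\]
for all probability measures $P=f^2\mu$ such that $f$ is bounded, Lipschitz, and vanishes where $\|L-\rho_*\|\ge\delta$.
\end{proposition}

\begin{proof}
Put
\[
 \tilde H:=\sum_i\br{H(P_i|\rho)}P,\qquad\cU:=2\br UP,\qquad S:=\sum_i\br{\|u_i\|_2^2}P .
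\]
These numbers are finite. By Han's inequality, Lemma~\ref{sub} and \eqref{k},
\begin{equation}\label{S}
 H(P|\Pi)\le\tilde H,\qquad S\le\sum_i\br{\|u_i\|_4^2}P\le C(\tilde H+1).
\end{equation}
Let $\eta>0$ be a small number, to be fixed in Step~3.

\smallskip\noindent\emph{Step 1} (The conditional partition functions).
Let $\|L-\rho_*\|\le\delta\le\delta_1$. By \eqref{k}, $e^{8|u_i|}\le e^{C(1+|y|)}w_{8L^i,r_1}$. So \eqref{r1} and Lemma~\ref{weight}(i) give $\br{e^{8|u_i|}}\rho\le C$. The function $G_\eps(L^i-(1-\frac1N)\rho)$ satisfies the same bound, and $u_i$ is this function minus its $\rho$-mean. By Lemma~\ref{one}(i), $\|u_i\|_4$ is therefore as small as we wish, eventually and uniformly in $x$ and $i$, if $\delta$ is small.

For $1\le a\le2$, Taylor's formula and H\"older's inequality give
\[
 \Bigl|\br{e^{au_i}}\rho-1-\frac{a^2}2\|u_i\|_2^2\Bigr|\le C\br{|u_i|^3e^{2|u_i|}}\rho\le C\|u_i\|_4^3 .
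\]
So we can choose $\delta=\delta(\eta)$ such that $|\Xi(au_i)-\frac{a^2}2\|u_i\|_2^2|\le\eta\|u_i\|_4^2$ on the support of $P$.

By \eqref{exact}, $H(P_i|\mu_i)=H(P_i|\rho)-\br{u_i}{P_i}+\Xi(u_i)$. Since $L^i\in\cM_{r_1}$ on the support of $P$, Lemma~\ref{one}(iii) gives $\sum_i\br{H(P_i|\mu_i)}P\le C\cE(f)$. Thus
\begin{equation}\label{A}
 \tilde H-\cU+\tfrac12S\le C\cE(f)+C\eta(\tilde H+1).
\end{equation}
The entropy inequality gives $\br{u_i}{P_i}\le\lambda H(P_i|\rho)+\lambda\Xi(u_i/\lambda)$. Thus
\begin{equation}\label{B}
 \cU-\frac S{2\lambda}\le\lambda\tilde H+C\eta(\tilde H+1).
\end{equation}
The constants $C$ here do not depend on $\eta$.

\smallskip\noindent\emph{Step 2} (The use of stability).
We claim that, eventually,
\begin{equation}\label{C}
 S-\lambda\,\cU\le\eta\tilde H+C_\eta .
\end{equation}
For $0<t\le1$ write $k=k'+k''$. Here $k'$ is the centring of $-\nu\log|y-z|_{\eps+t}$, and $k''$ is the centring of
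\[
 s_t(y-z):=\frac\nu2\log\Bigl(1+\frac t{|y-z|_\eps^2}\Bigr)>0 .
\]
The formula $\log(a/a')=\int_0^\infty(e^{-a's}-e^{-as})\,ds/s$ shows that $k'$ and $k''$ are mixtures of centred Gaussian kernels. So both are positive semidefinite, and their operators satisfy $0\le K'\le K$. Define $U'$, $U''$ and $u_i''$ from these kernels as before.

We first treat $k''$. Let $\sigma$ be the supremum of $\|s_t(\cdot-z)\|_4$ over $z$ and over the sequence. Since $\rho\le C$, we have $\sigma\to0$ as $t\to0$. Moreover, $\|k''(\cdot,z)\|_4\le4\sigma$ and $k''\ge-2\sigma$. By Lemma~\ref{sub},
\begin{equation}\label{u2}
 \sum_i\br{\|u_i''\|_2^2}P\le C\sigma^2(\tilde H+1).
\end{equation}
The function $-u_i''/\sigma$ has mean zero and is at most $2$, so $\Xi(-u_i''/\sigma)\le C\sigma^{-2}\|u_i''\|_2^2$. Apply the entropy inequality to each $P_i$ and sum. This gives
\begin{equation}\label{U2}
 -2\br{U''}P\le\sigma\tilde H+\frac C\sigma\sum_i\br{\|u_i''\|_2^2}P\le C\sigma(\tilde H+1).
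\end{equation}

We now treat $k'$. Put $u':=\int k'(\cdot,z)L(dz)$. The Cauchy--Schwarz inequality for the form $k'$ gives $\br{gu'}\rho^2\le\br{gK'g}\rho\iint k'\,dL\,dL$ for $g\in L^2(\rho)$. By \eqref{lambda},
\begin{equation}\label{u1}
 (1+\kappa)N\|u'\|_2^2\le\lambda N\iint k'\,dL\,dL=\lambda\Bigl(2U'+\frac1N\sum_ik'(x^i,x^i)\Bigr).
\end{equation}
By \eqref{k} for the parameter $\eps+t$ and $r=\sqrt t$, we have $k'(y,y)\le C_t(1+|y|)$. By the entropy inequality, $\br{\sum_i|x^i|}P\le\tilde H+CN$.

Finally, $u_i=u'+u_i''-k'(\cdot,x^i)/N$. Hence \eqref{u2} gives
\[
 S\le(1+\kappa)N\br{\|u'\|_2^2}P+C\sigma^2(\tilde H+1)+C .
\]
Insert \eqref{u1}, write $U'=U-U''$, and use \eqref{U2}. We obtain
\[
 S\le\lambda\,\cU+C(\sigma+\sigma^2)(\tilde H+1)+C_t(1+\tilde H/N).
\]
Taking $t$ small and then $N$ large proves \eqref{C}.

\smallskip\noindent\emph{Step 3}.
Multiply \eqref{B} by $2-\lambda$, multiply \eqref{C} by $(1-\lambda)/\lambda$, and add both to \eqref{A}. The terms $\cU$ and $S$ cancel, and we are left with
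\[
 (1-\lambda)^2\tilde H\le C\cE(f)+C\eta\tilde H+C_\eta .
\]
For $\eta$ small this gives $\tilde H\le C(\cE(f)+1)$. By \eqref{S}, \eqref{B} and \eqref{C}, also $|\cU|\le C(\tilde H+1)$.
\end{proof}

\subsection{Proof of the logarithmic Sobolev inequality completed}

\noindent\emph{Step 1} (A defect independent of $N$).
Take $\delta$ from Proposition~\ref{near}. The function $x\mapsto\|L-\rho_*\|$ is $N^{-1/2}$-Lipschitz. Choose Lipschitz functions $\chi_1,\chi_2$ of this quantity such that
\[
 \chi_1^2+\chi_2^2=1,\qquad|\nabla\chi_1|^2+|\nabla\chi_2|^2\le C/N,
\]
$\chi_1=0$ where $\|L-\rho_*\|\ge\delta$, and $\chi_2=0$ where $\|L-\rho_*\|\le\delta/2$. Proposition~\ref{far} for $f=\chi_2$ gives $\br{\chi_2^2}\mu\le C/N^2$.

Put $P^0:=\chi_1^2\mu/\br{\chi_1^2}\mu$. Eventually $P^0\le2\mu$. By \eqref{exact},
\begin{equation}\label{change}
 H(P|\mu)=H(P|\Pi)-\br UP+\log\mathcal Z .
\end{equation}
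Applying this identity and Proposition~\ref{near} to $P^0$, we get
\begin{equation}\label{Z}
 H(P^0|\Pi)\le C,\qquad\mathcal Z\le C .
\end{equation}

Now let $f$ be bounded and Lipschitz. By \eqref{change}, \eqref{Z} and Proposition~\ref{near},
\[
 \Ent_\mu(\chi_1^2f^2)\le C\cE(\chi_1f)+C\br{f^2}\mu .
\]
By \eqref{crude2} and Proposition~\ref{far}, $\Ent_\mu(\chi_2^2f^2)\le C\cE(\chi_2f)$. The functional $\Ent_\mu$ is subadditive, and $\cE(\chi_1f)+\cE(\chi_2f)\le\cE(f)+CN^{-1}\br{f^2}\mu$. So \eqref{defective} holds eventually.

\smallskip\noindent\emph{Step 2} (Removal of the defect).
Lemma~\ref{tight} now gives functions $0\le f\le1$ with $\cE(f)\to0$ and $\liminf\Var_\mu f>0$. We show that $\Var_\mu f\to0$.

Fix $M\ge1$ and put $\chi:=(2-|U|/M)_+\wedge1$. Let $x$ have law $\Pi$, and let $x'$ be obtained by resampling $x^i$. The function $\bar f_i=\br f{\mu_i}$ does not depend on $x^i$, so
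\[
 |(f\chi)(x)-(f\chi)(x')|\le(\chi|f-\bar f_i|)(x)+(\chi|f-\bar f_i|)(x')+|U(x)-U(x')|/M .
\]
Since $k$ is centred, $\br{U^2}\Pi\le C$ and $\mathbb E(U(x)-U(x'))^2\le C/N$. By \eqref{Z}, $\chi^2\Pi\le Ce^{2M}\mu$. By \eqref{r1} and McDiarmid's inequality, eventually
\[
 \Pi(L^i\notin\cM_{r_1})\le\Pi(\|L-\rho_*\|>\delta_1)\le e^{-cN}.
\]
The Efron--Stein inequality and Lemma~\ref{one}(iii) therefore give
\[
 \Var_\Pi(f\chi)\le Ce^{2M}\cE(f)+CNe^{-cN}+CM^{-2}.
\]
Also $\Pi(\chi\ne1)\le CM^{-2}$. Letting first $N\to\infty$ and then $M\to\infty$, we get $\Var_\Pi f\to0$.

Thus, for each $a>0$, the event $A:=\{|f-\br f\Pi|>a\}$ satisfies $\Pi(A)\to0$. By \eqref{Z} and the entropy inequality, $P^0(A)\le C/\log(1/\Pi(A))\to0$. Hence $\mu(A)\le P^0(A)+\br{\chi_2^2}\mu\to0$, and so $\Var_\mu f\to0$. This contradiction proves Theorem~\ref{thm-general}, and with it Theorem~\ref{thm-lsi}. \hfill\qed

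\section{Proof of Corollaries \ref{cor-mix} and \ref{cor-ks}}

\begin{proof}[Proof of Corollary~\ref{cor-mix}]
For $\eps>0$ the function $\log\mu$ has bounded Hessian. Hence $H(t):=H(P_t|\mu)$ is finite and locally absolutely continuous for $t>0$, and $H'=-4\cE(\sqrt{P_t/\mu})$, see \cite[Chapter~11]{AGS}. It\^o's formula, \eqref{V} and $x\cdot b\ge0$ give $\mathbb E|X_t|^2\le|x|^2+CN$.

Put $z(t):=(H(t)-C_1(N+|x|^2))/N$. If $C_1$ is large, \eqref{crude2} gives $z\le C\log(2-z')$, that is, $z'\le2-e^{z/C}$. This forces $z(1)\le C'$, whatever the behaviour of $z$ near $t=0$. For $t\ge1$, Theorem~\ref{thm-lsi} gives $H'\le-4H/\CLS$. The statement on total variation follows from Pinsker's inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ks}]
Let $m$ and $m'$ be two densities as in the statement, and fix $\eps>0$. As $N\to\infty$,
\[
 H(m^{\otimes N}|\mu)\ge H(m^{\otimes N}|\mu)-H(m'^{\otimes N}|\mu)
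 =N\bigl(\cF_\eps(m)-\cF_\eps(m')\bigr)+O(1).
\]
Put $f=\sqrt{m^{\otimes N}/\mu}$. Since $\nabla\log|\cdot|_\eps$ is bounded, the law of large numbers gives $4\cE(f)/N\to\cI_\eps(m)$. So Theorem~\ref{thm-lsi} yields
\[
 \cF_\eps(m)-\cF_\eps(m')\le\tfrac14\CLS\,\cI_\eps(m).
\]
The densities are bounded, so we can let $\eps\downarrow0$ by dominated convergence. The choice $m'=\rho$ gives the upper bound. The choice $m=\rho$ gives the lower bound, since $\cI_0(\rho)=0$.
\end{proof}

\section{Proof of the upper heat kernel bound}

From now on $V=0$, and constants depend only on $d$ and $\nu$. For $s>0$,
\begin{gather*}
 p_\eps(t,x,y)=s^{-dN/2}p_{\eps/s}(t/s,x/\sqrt s,y/\sqrt s),\\
 \varphi_{1,\eps/s}(y/\sqrt s)=\varphi_{s,\eps}(y)\le\varphi_{3s,\eps}(y)\le C^N\varphi_{s,\eps}(y).
\end{gather*}
So it is enough to prove, for all $\eps>0$ and with the weight $\varphi=\varphi_{1,\eps}$, the upper bound at $t=2$ and the lower bound at $t=3$.

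Let $\Lambda:=-\Delta+b\cdot\nabla$. Its form in $L^2(\varphi)$ is $\br{\nabla u\cdot\nabla v+v\,h\cdot\nabla u}\varphi$. Fix $\beta\in\R^{dN}$ and a non-zero $0\le u_0\in C_c^\infty$, and put
\[
 u(t):=e^{\beta\cdot x}e^{-t\Lambda}(e^{-\beta\cdot x}u_0).
\]
For $\eps>0$ the drift is smooth and bounded, and $\varphi$ is bounded and Lipschitz. So $u$ and $\nabla u$ have Gaussian decay, which justifies the following calculation.

Write $\|\cdot\|_q$ for the norm of $L^q(\varphi)$. Let $q=q(t)\ge2$ be increasing, and put $g:=(u/\|u\|_q)^{q/2}$. Then
\begin{align*}
 \frac d{dt}\log\|u\|_q={}&\frac{q'}{q^2}\br{g^2\log g^2}\varphi-\frac{4(q-1)}{q^2}\cD(g)
 +\frac{2(q-2)}q\br{g\,\beta\cdot\nabla g}\varphi\\
 &+|\beta|^2-\frac2q\br{g\,h\cdot\nabla g}\varphi+\br{g^2\,h\cdot\beta}\varphi .
\end{align*}
Since $\varphi\ge1$, Proposition~\ref{euclid} bounds the first bracket. By \eqref{h} and Young's inequality,
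\begin{equation}\label{davies}
 \frac d{dt}\log\|u\|_q\le C\frac{q'}{q^2}N\log\Bigl(2+\frac{\cD(g)}N\Bigr)-\frac{\cD(g)}q+Cq(N+|\beta|^2).
\end{equation}
Take $q(t)=2(1-t)^{-1/2}$, so that $q'/q^2=q/8$. Maximizing over the value of $\cD(g)$, we see that the right-hand side is at most $C(N+|\beta|^2)\,q\log q$. This is integrable on $[0,1)$, so
\[
 \|u(1)\|_\infty\le e^{C(N+|\beta|^2)}\|u_0\|_2 .
\]

For the adjoint semigroup in $L^2(\varphi)$, the two terms containing $h$ become
\[
 -\frac{2(q-1)}q\br{g\,h\cdot\nabla g}\varphi-\br{g^2\,h\cdot\beta}\varphi ,
\]
and \eqref{davies} still holds. By duality and the semigroup property, $e^{\beta\cdot x}e^{-2\Lambda}e^{-\beta\cdot x}$ maps $L^1(\varphi)$ to $L^\infty$ with norm at most $e^{C(N+|\beta|^2)}$. In terms of kernels,
\[
 p_\eps(2,x,y)\le e^{C(N+|\beta|^2)-\beta\cdot(x-y)}\varphi(y).
\]
The choice $\beta=(x-y)/(2C)$ gives the upper bound in \eqref{heat}. \hfill\qed

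\section{Proof of the lower heat kernel bound}

We use the following case of the Lov\'asz local lemma, see \cite[Theorems~1.1 and~2.1]{HSS}. Let $n$ events be determined by a family of independent random variables. Suppose that each event shares variables with at most $D$ others and has probability at most $a(1-a)^D$, where $0<a<1$. Let $\Omega$ be the event that none of them occurs. Then
\begin{equation}\label{lll}
 \mathbb P(\Omega)\ge(1-a)^n,\qquad\mathbb P(E\mid\Omega)\le(1-a)^{-l}\,\mathbb P(E)
\end{equation}
for every event $E$ that shares variables with at most $l$ of the $n$ events.

\begin{lemma}\label{gauss}
Let $G$ be a Gaussian vector in $\R^d$ with mean $a$ and covariance $\sigma I$, where $0<\sigma\le3$. Put $R^2:=|a|^2+\sigma$. Then, for $\ell\ge1$,
\[
 \mathbb E|G|^{-1}\le\frac CR,\qquad\mathbb E(|G|^2+\sigma)^{-1}\le\frac C{R^2},\qquad
 \mathbb E\bigl[|G|^{-2}\mathbf 1_{|G|>e^{-\ell}}\bigr]\le\frac{C\ell}{R^2}.
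\]
\end{lemma}

\begin{proof}
The contribution of $\{|G|\ge R/2\}$ satisfies all three bounds. On $B(0,R/2)$ the density of $G$ is at most $C\sigma^{-d/2}e^{-cR^2/\sigma}\le C\sigma R^{-d-2}$. The Lebesgue integrals of the three functions over this ball are at most $CR^{d-1}$, $CR^d/\sigma$ and $CR^{d-2}(\ell+\log_+R)$. Finally, $\sigma\le R^2$ and $\sigma R^{-2}\log_+R\le C$.
\end{proof}

\begin{proposition}\label{bridge}
If $1\le T\le3$ and the configurations $x,y$ have no collisions, then
\[
 p_\eps(T,x,y)\ge\Bigl(\frac{\psi(y)}{\psi(x)}\Bigr)^{1/2}
 \exp\bigl\{-C\bigl(N+N\Phi(x)+N\Phi(y)+|x-y|^2\bigr)\bigr\}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1}. We have $\psi^{1/2}\Lambda\psi^{-1/2}=-\Delta+\frac14|b|^2-\frac12\Div b$, and $\Div b\ge0$ because $d\ge2$. By the Feynman--Kac formula,
\begin{equation}\label{fk}
 p_\eps(T,x,y)\ge\Bigl(\frac{\psi(y)}{\psi(x)}\Bigr)^{1/2}\frac{e^{-|x-y|^2/(4T)}}{(4\pi T)^{dN/2}}\,
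 \mathbb E\exp\Bigl(-\frac14\int_0^T|b(Z_t)|^2dt\Bigr).
\end{equation}
Here $Z^1,\dots,Z^N$ are independent Brownian bridges. The vector $Z_t$ has mean $a_t=x+\frac tT(y-x)$ and covariance $\sigma_tI$, where $\sigma_t=2t(T-t)/T$. For $d=2$ the mean of the integral in \eqref{fk} is unbounded as $\eps\downarrow0$. So we condition before using Jensen's inequality.

Put $\phi(z):=\log(1+|z|^{-2})$ and
\[
 \theta_{ij}(t):=\frac1{|a_t^{ij}|^2+\sigma_t},\qquad
 M_{ij}:=1+\phi(x^{ij})+\phi(y^{ij})+|x^{ij}-y^{ij}| .
\]
Since $\phi(z)^2\le C|z|^{-\gamma}$,
\begin{equation}\label{M}
 \frac1N\sum_{i\ne j}M_{ij}^2\le C\bigl(N+N\Phi(x)+N\Phi(y)+|x-y|^2\bigr).
\end{equation}
Let $t_0:=\frac12(|x^{ij}|^2\wedge1)/(1+|x^{ij}-y^{ij}|)$. For $t\le t_0$ we have $|a_t^{ij}|\ge|x^{ij}|/2$. For $t_0\le t\le T/2$ we have $\sigma_t\ge t$. The second half of $[0,T]$ is symmetric. Hence
\begin{equation}\label{theta}
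 \int_0^T\theta_{ij}(t)\,dt\le CM_{ij}.
\end{equation}

\smallskip\noindent\emph{Step 2} (Close encounters).
Let $\ell_{ij}:=C_2NM_{ij}$ with $C_2\ge1$, and let
\[
 A_{ij}:=\Bigl\{\min_{0\le t\le T}|Z_t^{ij}|\le e^{-\ell_{ij}}\Bigr\}.
\]
Let $\tau$ be the first time at which $|Z^{ij}_t|\le e^{-\ell_{ij}}$. Away from the origin, $\Delta\phi\le2d$ and $|\nabla\phi(z)|\le2/|z|$. The drift of $Z^{ij}$ is $(y^{ij}-Z_t^{ij})/(T-t)$. So It\^o's formula gives
\[
 2\ell_{ij}\,\mathbb P(\tau\le T/2)\le\mathbb E\phi(Z^{ij}_{\tau\wedge T/2})
 \le\phi(x^{ij})+C+C\int_0^{T/2}|y^{ij}|\,\mathbb E|Z_t^{ij}|^{-1}dt\le CM_{ij}.
\]
In the last step we used Lemma~\ref{gauss}, $|y^{ij}|\le|a_t^{ij}|+|x^{ij}-y^{ij}|$ and $\sigma_t\ge t$. The interval $[T/2,T]$ is treated by time reversal. So we can fix $C_2$ such that $\mathbb P(A_{ij})\le1/(16N)$.

Apply \eqref{lll} to the events $A_{ij}$, $i<j$. The independent variables are the $N$ paths, $a=1/N$ and $D=2N$. Since $(1-1/N)^N\ge\frac14$, we obtain
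\[
 \mathbb P(\Omega)\ge2^{-N},\qquad\mathbb E[F\mid\Omega]\le64\,\mathbb EF
\]
for every $F\ge0$ that depends on at most three paths.

\smallskip\noindent\emph{Step 3}.
We have $|b(Z_t)|^2\le\nu^2N^{-2}\sum_i\sum_{j,k\ne i}|Z_t^{ij}|^{-1}|Z_t^{ik}|^{-1}$. For $j\ne k$, condition on $Z^i_t$ and use the first two bounds of Lemma~\ref{gauss}. This gives
\[
 \mathbb E\bigl[|Z_t^{ij}|^{-1}|Z_t^{ik}|^{-1}\bigr]\le C(\theta_{ij}+\theta_{ik}).
\]
For $j=k$ we use that $|Z_t^{ij}|>e^{-\ell_{ij}}$ on $\Omega$. The third bound then gives $\mathbb E[|Z_t^{ij}|^{-2}\mid\Omega]\le C\ell_{ij}\theta_{ij}$. By \eqref{theta},
\[
 \mathbb E\Bigl[\int_0^T|b(Z_t)|^2dt\Bigm|\Omega\Bigr]
 \le\frac C{N^2}\sum_{i\ne j}(N+\ell_{ij})M_{ij}\le\frac CN\sum_{i\ne j}M_{ij}^2 .
\]
Restrict the expectation in \eqref{fk} to $\Omega$, apply Jensen's inequality to the conditional law, and use \eqref{M}.
\end{proof}

\subsection*{Proof of the lower bound in Theorem \ref{thm-heat} completed}
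Let $X_t$ solve \eqref{sde} with $X_0=x$. The upper bound and \eqref{mass} give $\mathbb E\,e^{c|X_t-x|^2/t}\le C^N$. Hence $\mathbb E|X_t-x|^2\le CNt$. For $t>0$ the law of $X_t$ has a smooth density, so Lemma~\ref{virial} gives
\[
 \frac d{dt}\mathbb E\Psi(X_t)=\mathbb E(\Div Y-b\cdot Y)(X_t)\ge\gamma N\,\mathbb E\Phi(X_t)-CN .
\]
Since $\Psi$ is $\sqrt N$-Lipschitz, $\mathbb E\Psi(X_1)-\Psi(x)\le CN$. Therefore $\int_0^1\mathbb E\Phi(X_t)\,dt\le C$. By Markov's inequality there are a constant $C_3$ and a time $s_x\in(0,1)$ such that $X_{s_x}$ lies in
\[
 A_x:=\{x':\ |x'-x|^2\le C_3N,\ \Phi(x')\le C_3\}
\]
with probability at least $\frac12$. Define $s_y$ and $A_y$ in the same way, and put $T:=3-s_x-s_y\in[1,3]$. By the semigroup property and reversibility with respect to $\psi$,
\[
 p_\eps(3,x,y)=\iint p_\eps(s_x,x,x')\,p_\eps(T,x',y')\,\frac{\psi(y)}{\psi(y')}\,p_\eps(s_y,y,y')\,dx'dy' .
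\]
Restrict the integral to $A_x\times A_y$ and apply Proposition~\ref{bridge}. This gives
\[
 p_\eps(3,x,y)\ge e^{-C(N+|x-y|^2)}\inf_{x'\in A_x,\ y'\in A_y}\frac{\psi(y)}{\sqrt{\psi(x')\psi(y')}} .
\]
By \eqref{h}, replacing $\psi$ by $\varphi$ in the quotient changes it by a factor at most $e^{C(N+|x-y|^2)}$. By \eqref{Phi}, $\varphi\le C^N$ on $A_x\cup A_y$. Thus
\[
 p_\eps(3,x,y)\ge e^{-C(N+|x-y|^2)}\varphi(y),
\]
and Theorem~\ref{thm-heat} is proved. \hfill\qed

\end{document}
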